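\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{remark}[defi]{Remark}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{assum}[defi]{Assumption}
\newtheorem{prop}[defi]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Stochastic mean curvature flow with distributional forcing]{Well-posedness of stochastic mean curvature flow with distributional forcing and transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
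\maketitle

\section*{Abstract}

We study hypersurfaces that move by mean curvature, a forcing term, a transport term and a spatially constant white noise. The forcing and the transport are only bounded and measurable or, more generally, distributions in $L^\infty_tC^{-\alpha}_x$ with $\alpha<1/9$. We prove that the level set equation on the torus is well posed in every dimension, for every positive noise intensity, and past singularities. All bounded sequences of regularisations of the coefficients lead to the same adapted solution, and this solution is H\"older continuous with respect to a norm that metrises convergence in the sense of distributions. The same holds for the set that evolves from any $C^2$ domain. Without noise these statements fail, even for bounded coefficients.

\section{Introduction}

This paper is concerned with existence, uniqueness and stability for a closed hypersurface that moves with outer normal velocity
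\begin{equation}\label{law}
V=-H+f^0(t,x)+f^1(t,x)\cdot\nu+\sigma\dot B_t .
\end{equation}
Here $H$ is the mean curvature, $\nu$ the outer normal and $B$ a real Brownian motion. The forcing $f^0$ and the velocity field $f^1$ describe the medium. Such laws model phase boundaries in heterogeneous materials and interfaces carried by a fluid, and in both situations the medium is often irregular. Since the hypersurface develops singularities, it is represented as a level set of the solution of
\begin{equation}\label{spde}
\dd u=\Big[\Delta u-\frac{D^2u\,Du\cdot Du}{|Du|^2}+f^0|Du|-f^1\cdot Du\Big]\dd t+\sigma|Du|\circ\dd B_t,\qquad u(0,\cdot)=u_0 .
\end{equation}

For $\sigma=0$ this approach goes back to \cite{CGG,ES}, and it applies to coefficients that are Lipschitz in $x$ (see \cite{GGIS,BSS,Giga}). Much less is known below that regularity. Planar curves with a bounded forcing were studied in \cite{CNV}, where solutions are constructed by compactness. Brakke flows with a Sobolev transport term were constructed in \cite{LST,TT}. A comparison principle for a piecewise Lipschitz forcing was obtained in \cite{DS}. No general uniqueness theorem is possible, because flat hypersurfaces solve an ordinary differential equation and Peano's example applies. This is pointed out in \cite[Section 9.1]{TT}, where the authors ask to what extent uniqueness is generic.

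For ordinary differential equations, noise removes this obstruction. Equations with a bounded measurable drift and an additive Brownian motion have a unique strong solution \cite{Zv,Ver,Davie}, and a similar effect holds for the linear transport equation \cite{FGP}. In the plane the result stops at bounded drifts. It was recently shown in \cite{HR} that pathwise uniqueness can fail for drifts in $L^\infty_tC_x^{-\alpha}$, however small $\alpha>0$ is.

For $\sigma>0$ and regular coefficients, equation \eqref{spde} belongs to the theory of pathwise viscosity solutions of Lions and Souganidis \cite{LS,Soug}. The noise is known to select one evolution in certain examples of fattening \cite{DLN,SY}, and related noises improve second derivative bounds for Hamilton--Jacobi equations \cite{GG}. We are not aware of any result in which noise compensates for rough coefficients in \eqref{spde}. The usual arguments meet two difficulties. First, there is one Brownian motion for an infinite dimensional state, so Girsanov's theorem cannot remove a forcing that depends on $x$. Second, the equation is nonlinear and degenerate, and its solutions are not smooth, so no linear Kolmogorov equation is available for a Zvonkin transformation.

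We show that one Brownian motion nevertheless suffices, and that hypersurfaces tolerate rougher media than points do. Let $f=(f^0,f^1)$ belong to $L^\infty_tC_x^{-\alpha}$ with $0\le\alpha<1/9$, where $\alpha=0$ means bounded and measurable. Theorem \ref{main} states that the solution map of \eqref{spde} extends uniquely to such $f$, with a H\"older estimate in a weak norm. Theorem \ref{fronts} gives the same conclusion for the set that evolves from a given $C^2$ domain. The class of coefficients includes $L^\infty_tL^p_x$ for $p>9d$ and, when $d=2$, almost every sample of the Gaussian free field. As consequences, we find that a rapidly oscillating medium acts through its plain average, and we obtain path-by-path uniqueness when $f$ is bounded and continuous almost everywhere.

The proof compares the flows in two successive mollifications of the medium. We keep the two hypersurfaces apart by a small gap that depends on time, position and normal direction. The gap solves a linear equation in which curvature averages the medium along the hypersurface and noise averages it across. All errors are then dominated by a small \emph{constant} forcing, which the Cameron--Martin theorem removes at a cost that does not depend on the medium.

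Several of these ingredients have a history. The gap is a perturbed test function in the sense of \cite{Evans}, evaluated along the doubling variable as in \cite{CDI}. Gaps that depend on the position were used for forced curvature flow in \cite{CM}. The averaging estimate is a form of the It\^o--Tanaka trick of \cite{FGP}. Comparison was combined with a change of measure in \cite{GP}, and paying for an error with a small drift is the principle of the generalised couplings in \cite{KS,BM}.

Three limitations should be stated. For general $f$, solutions are defined by regularisation, as is customary for distributional coefficients. We do not prove that $u$ is continuous in $x$. We also do not claim that $1/9$ is optimal, although Remark \ref{half} shows that our estimates fail at $\alpha=1/2$.

Section \ref{setting} fixes the notation and recalls known results. Section \ref{regular} contains the a priori estimates for regular coefficients. The main theorem is proved in Section \ref{rough}, and Section \ref{appl} treats evolving sets and bounded coefficients. The doubling of variables argument is given in the Appendix.

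\section{General setting and notation}\label{setting}

\subsection{Notation}
We fix $d\ge2$, $T>0$ and $\sigma>0$, and put $\T=\R^d/2\pi\mathbb{Z}^d$ and $Q=[0,T]\times\T$. The process $B$ is a standard real Brownian motion with its natural filtration, and $\beta=\sigma B$. All paths are real functions on $[0,T]$ that vanish at $0$. We use the following notation.
\begin{itemize}
\item $\hat p=p/|p|$ for $p\ne0$, and $\Pi(\nu)=I-\nu\otimes\nu$ for a unit vector $\nu$. The standard basis of $\R^d$ is $(e_i)$.
\item A \emph{field} is a function or distribution $f=(f^0,f^1)$ on $Q$ with values in $\R\times\R^d$. We write $f[\nu]=f^0+f^1\cdot\nu$ and $|f|=|f^0|+|f^1|$. For a scalar $c$ we write $f+c=(f^0+c,f^1)$. The inequality $f\le g$ means that $f[\nu]\le g[\nu]$ for all unit vectors $\nu$.
\item $\Reg$ is the set of \emph{regular} fields. These are continuous on $Q$ and Lipschitz in $x$, uniformly in $t$.
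\item $f_N=e^{N^{-2}\Delta}f$ is the mollification of $f$ in space at scale $1/N$, for real $N\ge1$.
\item For $0\le\alpha<1$, $\X_\alpha$ is the space of fields, weakly measurable in $t$, such that
\[
\|f\|_{-\alpha}:=\esssup_{t\le T}\ \sup_{N\ge1}N^{-\alpha}\|f_N(t,\cdot)\|_\infty<\infty .
\]
Its closed ball of radius $K$ is $\X_\alpha(K)$. Thus $\X_0=L^\infty(Q)$, and for $\alpha>0$ the norm is equivalent to that of $L^\infty_tC^{-\alpha}_x$, where $C^{-\alpha}=B^{-\alpha}_{\infty,\infty}$.
\item With $\mathcal{F}f(t,k)$ the Fourier coefficients of $f(t,\cdot)$, the weak norm is
\[
\|f\|_*:=\sup_{t\le T}\ \sup_{k\in\mathbb{Z}^d}\frac1{1+|k|}\Big|\int_0^t\mathcal{F}f(s,k)\,\dd s\Big| .
\]
\end{itemize}

For $f\in\X_\alpha(K)$ we have $|\mathcal{F}f(t,k)|\le CK(1+|k|)^\alpha$. By the Arzel\`a--Ascoli theorem, a sequence in $\X_\alpha(K)$ therefore converges for $\|\cdot\|_*$ if and only if it converges in the sense of distributions. Mollification in space and time shows that $\Reg\cap\X_\alpha(K)$ is dense in $\X_\alpha(K)$ for $\|\cdot\|_*$.

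\subsection{Preliminary results}
For $f\in\Reg$ and a $C^1$ path $\zeta$, consider
\begin{equation}\label{pde}
\partial_tu=\tr\big(\Pi(\nu)D^2u\big)+\big(f(t,x)[\nu]+\dot\zeta_t\big)|Du|,\qquad \nu=-\frac{Du}{|Du|}.
\end{equation}
Solutions are understood in the viscosity sense, with the semicontinuous envelopes of the right side at $Du=0$. The following facts are classical (see \cite{GGIS} and \cite[Chapters 3 and 4]{Giga}).

\begin{thm}\label{classical}
A bounded upper semicontinuous subsolution of \eqref{pde} that lies below a bounded lower semicontinuous supersolution at some time stays below it. For every $u_0\in C(\T)$ there is a unique continuous solution $u^{f,\zeta}$ with initial value $u_0$. If $\Theta$ is continuous and nondecreasing, and $u$ is a subsolution or a supersolution on an open set, then so is $\Theta(u)$.
\end{thm}

In particular, $u^{f,\zeta}$ takes its values in $[\min u_0,\max u_0]$. It is nondecreasing in $f$ and in $u_0$, and the map $u_0\mapsto u^{f,\zeta}$ is a contraction for the supremum norm.

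The next lemma follows from the Cameron--Martin formula and Pinsker's inequality.

\begin{lemm}\label{CMlem}
Let $\Phi$ be a Borel function of a continuous path with values in $[0,1]$, and let $\phi_1,\phi_2\in L^2(0,T)$. Then
\[
\Big|\E\,\Phi\Big(\beta+\int_0^\cdot\phi_1\Big)-\E\,\Phi\Big(\beta+\int_0^\cdot\phi_2\Big)\Big|\le\frac{\|\phi_1-\phi_2\|_{L^2}}{2\sigma}.
\]
\end{lemm}

\section{The level set equation with regular fields}\label{regular}

In this section we compare solutions of \eqref{pde} for different fields and paths. Unless otherwise stated, all solutions start from the same function $u_0$, which is Lipschitz with constant $\ell$. In the first lemma, $\rho(t,x,z)$ is the gap that is maintained between two level sets at the point $x$ and in the direction $\hat z$.

\begin{lemm}[A priori estimate]\label{gap}
Let $f,g\in\Reg$ and let $\zeta,\eta$ be $C^1$ paths. Let $\rho>0$ be defined on $Q\times(\R^d\setminus\{0\})$, of class $C^1$ in $t$ and $C^2$ in $(x,z)$, and homogeneous of degree zero in $z$. Put
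\[
\Psi=|z|-\rho,\qquad q=D_z\Psi,\qquad p=q-D_x\Psi,\qquad w_i=\big(\Pi(\hat p)e_i,\ (\Pi(\hat q)-\Pi(\hat p))e_i\big).
\]
Suppose that at every point where $\rho\le|z|\le2\rho$ we have $p\ne0$ and
\begin{equation}\label{gapineq}
\partial_t\rho+\sum_{i=1}^dD^2_{(x,z)}\Psi\,w_i\cdot w_i+\big(f(t,x)[\hat p]+\dot\zeta_t\big)|p|-\big(g(t,x+z)[\hat q]+\dot\eta_t\big)|q|\le0 .
\end{equation}
Then $u^{f,\zeta}\le u^{g,\eta}+2\ell\max\rho(0,\cdot,\cdot)$ on $Q$.
\end{lemm}

Note that $|q|\ge1$, since $D_z\rho$ is orthogonal to $z$. The proof is given in Appendix \ref{app}.

\begin{lemm}\label{paths}
Let $f\in\Reg$ have Lipschitz constant $L$ in $x$, and let $\zeta,\eta$ be $C^1$ paths with $\|\zeta-\eta\|_\infty\le r$, where $r>0$. Then
\begin{align}
\|u^{f,\zeta}-u^{f,\eta}\|_\infty&\le6\ell e^{3LT}r,\label{path1}\\
u^{f,\zeta}&\le u^{f+6Lr,\eta}+6\ell r.\label{path2}
\end{align}
\end{lemm}

\begin{proof}
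Take $\rho=R(t)+\eta_t-\zeta_t$ with $R\ge2r$, so that $R/2\le\rho\le3R/2$. Then $p=q=\hat z$, and the left side of \eqref{gapineq} equals
\[
\dot R(t)+f(t,x)[\hat z]-g(t,x+z)[\hat z],\qquad\text{where }|z|\le3R(t).
\]
For \eqref{path1}, choose $g=f$ and $R(t)=2re^{3L(T-t)}$, and then exchange $\zeta$ and $\eta$. For \eqref{path2}, choose $g=f+6Lr$ and $R=2r$.
\end{proof}

By \eqref{path1}, the map $\zeta\mapsto u^{f,\zeta}\in C(Q)$ extends continuously to all continuous paths. By contraction, this remains true for every $u_0\in C(\T)$. The extension is the pathwise solution of \cite{LS,Soug}. Its value at time $t$ depends only on the path up to time $t$. Inequalities \eqref{path1} and \eqref{path2}, the properties listed after Theorem \ref{classical}, and the invariance under $\Theta$ all pass to the limit. So does the identity
\begin{equation}\label{shift}
u^{f+\phi,\zeta}=u^{f,\zeta+\int_0^\cdot\phi},\qquad\phi\in C([0,T]).
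\end{equation}
For $f\in\Reg$, the solution of \eqref{spde} is $u^f:=u^{f,\beta}$.

\section{The level set equation with rough fields}\label{rough}

We now pass to rough fields. The exponents are fixed as follows.

\begin{assum}\label{exps}
We have $0\le\alpha<\frac19$, $0<\gamma<\frac{1-9\alpha}8$ and $K\ge1$. We put $\theta=\frac{\gamma}{d+5}$.
\end{assum}

\begin{defi}\label{def}
An approximating sequence for $f\in\X_\alpha$ is a sequence of regular fields $f^{(n)}$ that is bounded in $\X_\alpha$ and converges to $f$ in the sense of distributions. A progressively measurable random field $u$ is a solution of \eqref{spde} if, for some approximating sequence, $u^{f^{(n)}}(t,x)\to u(t,x)$ in probability for every $(t,x)\in Q$.
\end{defi}

Below, $C$, $C_0$ and $N_0$ denote constants that depend only on $d,T,\sigma,\alpha,\gamma$ and $K$. The value of $C$ may change from line to line, and $N_0$ is enlarged when needed. Our main result is the following.

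\begin{thm}[Well-posedness]\label{main}
Suppose Assumption \ref{exps} holds and let $u_0\in C(\T)$.
\begin{itemize}
\item[(i)] For every $f\in\X_\alpha$, equation \eqref{spde} has a solution $u^f$, which is unique up to modification. For every approximating sequence, $\sup_Q\E|u^{f^{(n)}}-u^f|\to0$.
\item[(ii)] If $u_0$ is Lipschitz with constant $\ell$, then for all $f,g\in\X_\alpha(K)$,
\begin{equation}\label{holder}
\sup_{(t,x)\in Q}\E\big|u^f(t,x)-u^g(t,x)\big|\le C\ell\,\|f-g\|_*^{\theta}.
\end{equation}
\item[(iii)] Up to modification, the map $u_0\mapsto u^f$ preserves order and commutes with continuous nondecreasing functions.
\end{itemize}
\end{thm}

The proof has three steps. We first compare two fields that are smooth at scale $1/N$, with an error given by a corrector. We then show that the corrector is small in the two cases that we need. Finally we sum over dyadic scales and apply Lemma \ref{CMlem}.

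\subsection{A family of correctors}
To each $N\ge1$ we attach the numbers
\begin{equation}\label{scales}
a=N^\alpha,\quad\lambda=N^{-\gamma},\quad M=N^{\frac{1-9\alpha}8-\gamma},\quad r=\frac{\lambda}{aN},\quad\tau=\Big(\frac{Ma}{\lambda N}\Big)^2,\quad\delta=\Big(\frac rM\Big)^2 .
\end{equation}
Here $a$ is the size of the field, $\lambda$ the error in the velocity, $r$ the gap, and $\tau$ the time over which the field is averaged. The factor $M$ absorbs the fluctuations of $\beta$. These numbers satisfy
\begin{equation}\label{balance}
M^8a^9=\lambda^8N,\qquad N^{-2}\le\tau\le1,\qquad\lambda\ge N^{-1}.
\end{equation}
If $f\in\Reg\cap\X_\alpha(K)$, the smoothing property of the heat semigroup shows that $h=f_N$ and $h=f_{2N}$ have continuous space derivatives with
\begin{equation}\label{smooth}
\|D_x^kh\|_\infty\le CaN^k,\qquad k=0,1,2.
\end{equation}

Let $\Omega_N$ be the event that $|\beta_t-\beta_s|\le M\sqrt{|t-s|\vee\delta}$ for all $s,t\in[0,T]$. Choose $\kappa\in(0,1/2)$, independent of $N$, with $\delta^{-\kappa}\le M^{1/2}$. Outside $\Omega_N$, the H\"older seminorm of $\beta$ of order $1/2-\kappa$ exceeds $M^{1/2}$. This seminorm has moments of all orders, so
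\begin{equation}\label{Omega}
\PP(\Omega_N^c)\le C/N .
\end{equation}
In the rest of this section, $\zeta$ denotes the $C^1$ path $\zeta_t=\delta^{-1}\int_{t-\delta}^t\beta_{s\vee0}\,\dd s$. On $\Omega_N$ it satisfies
\begin{equation}\label{zeta}
\|\zeta-\beta\|_\infty\le r,\qquad\|\dot\zeta\|_\infty\le M^2/r,\qquad|\zeta_t-\zeta_s|\le M|t-s|^{1/2}.
\end{equation}
The last bound follows from the second when $|t-s|\le\delta$, and by averaging otherwise.

Let $\mathcal{N}$ be the standard Gaussian law on $\R^d$. For a field $h$ satisfying \eqref{smooth}, a path $\eta$ and $z\ne0$, we define the corrector
\begin{equation}\label{psi}
\psi^{h,\eta}(t,x,z)=\int_0^te^{-\frac{t-s}\tau}\int_{\R^d}h\Big(s,\,x+\sqrt{2(t-s)}\,\Pi(\hat z)\xi-(\eta_t-\eta_s)\hat z\Big)[\hat z]\;\mathcal{N}(\dd\xi)\,\dd s .
\end{equation}
The function $\psi=\psi^{h,\zeta}$ has the smoothness and homogeneity required in Lemma \ref{gap}. By Duhamel's formula,
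\begin{equation}\label{cell}
\partial_t\psi=\tr\big(\Pi(\hat z)D_x^2\psi\big)-\dot\zeta_t\,\hat z\cdot D_x\psi+h[\hat z]-\psi/\tau .
\end{equation}
On $\Omega_N$, the $z$-derivatives of order $j=1,2$ of the space argument of $h$ in \eqref{psi} are bounded by $C(|\xi|+M)\sqrt{t-s}\,|z|^{-j}$. Since $N\sqrt\tau\ge1$, the chain rule and \eqref{smooth} give
\begin{equation}\label{psibounds}
|D_x^kD_z^j\psi|\le Ca\tau N^k\Big(\frac{MN\sqrt\tau}{|z|}\Big)^j\quad\text{on }\Omega_N,\qquad j+k\le2 .
\end{equation}

\begin{prop}\label{onescale}
Let $N\ge N_0$ and let $f,g\in\Reg$ satisfy \eqref{smooth}. On $\Omega_N$, for all $|c|\le1$,
\[
u^{f+c}\le u^{g+c+\Lambda}+C\ell r,\qquad\text{where }\Lambda=\tau^{-1}\|\psi^{f-g,\zeta}\|_\infty+C\lambda .
\]
\end{prop}

\begin{proof}
The fields have Lipschitz constant $CaN$, and $aNr=\lambda$. By \eqref{path2} and \eqref{zeta}, we may pass from $\beta$ to $\zeta$ and back, at the cost of $C\lambda$ in the forcing and $C\ell r$ in the solution. It is thus enough to prove that
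\[
u^{f+c,\zeta}\le u^{g+c+\Lambda,\zeta}+3\ell r\qquad\text{for }|c|\le C,
\]
with $\Lambda$ of the stated form. We apply Lemma \ref{gap} with $\eta=\zeta$ and $\rho=r-\psi$, where $\psi=\psi^{h,\zeta}$ and $h=f-g$.

Put $A=MN\sqrt\tau/r$ and $\mu=a\tau A$. From \eqref{scales} and \eqref{balance} we compute
\begin{equation}\label{arith}
N\le\frac1r\le A,\qquad\mu=\Big(\frac aN\Big)^{1/2},\qquad a\mu\le a\tau N^2\mu=\frac{\lambda^2}{M^2a}\le\lambda,\qquad\frac{M^2}r\,a\tau N\mu=\lambda .
\end{equation}
By \eqref{psibounds}, $|\psi|\le Ca\tau\le C\mu r$. Since $\mu\to0$, we have $r/2\le\rho\le3r/2$ for $N\ge N_0$. Hence \eqref{gapineq} has to be checked only for $r/2\le|z|\le3r$. In this region \eqref{psibounds} reads $|D^k_xD^j_z\psi|\le Ca\tau N^kA^j$. As $q=\hat z+D_z\psi$ and $p=q-D_x\psi$, we get
\[
|p-\hat z|+|q-\hat z|\le C\mu,\qquad|p-q|+|\Pi(\hat p)-\Pi(\hat q)|\le Ca\tau N .
\]
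In particular $p\ne0$. We now estimate the terms of \eqref{gapineq}.

\emph{The curvature term.} We have $|D_z^2\Psi|\le C/r+Ca\tau A^2\le CA$. Therefore
\begin{align*}
\sum_iD^2_{(x,z)}\Psi\,w_i\cdot w_i&\le\tr\big(\Pi(\hat p)D_x^2\psi\big)+C(a\tau NA)(a\tau N)+CA(a\tau N)^2\\
&\le\tr\big(\Pi(\hat z)D_x^2\psi\big)+Ca\tau N^2\mu .
\end{align*}

\emph{The noise term.} On the segment from $q$ to $p$, the gradient of the Euclidean norm is within $C\mu$ of $\hat z$. By \eqref{zeta},
\[
\dot\zeta_t\big(|p|-|q|\big)\le-\dot\zeta_t\,\hat z\cdot D_x\psi+C\,\frac{M^2}r\,a\tau N\mu .
\]

\emph{The forcing term.} By \eqref{smooth}, and since $|q|\ge1$ and $\Lambda\ge0$,
\[
(f+c)(t,x)[\hat p]\,|p|-(g+c+\Lambda)(t,x+z)[\hat q]\,|q|\le h(t,x)[\hat z]+Ca\mu+CaNr-\Lambda .
\]

By \eqref{arith}, each error term is at most $C\lambda$. We add the three bounds to $\partial_t\rho=-\partial_t\psi$ and use \eqref{cell}. The left side of \eqref{gapineq} is then at most $\psi/\tau+C\lambda-\Lambda$, which is nonpositive by the choice of $\Lambda$.
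\end{proof}

\subsection{Uniform bounds for the correctors}
The bound \eqref{psibounds} only gives $|\psi|/\tau\le Ca$. The next lemma improves this to $C\lambda$ for the difference of two successive mollifications. Here curvature and noise act together.

\begin{lemm}\label{average}
Let $f\in\Reg\cap\X_\alpha(K)$ and $h=f_{2N}-f_N$. There is an event contained in $\Omega_N$, of probability at least $1-C/N$, on which $\|\psi^{h,\zeta}\|_\infty\le C\lambda\tau$.
\end{lemm}

\begin{proof}
We can write $h=\Delta G$, where
\[
G=-\int_{(2N)^{-2}}^{N^{-2}}e^{s\Delta}f\,\dd s,\qquad\|G\|_\infty\le CaN^{-2}.
\]
Fix $(t,x)\in Q$ and a unit vector $\nu$. The process $W_s=\beta_t-\beta_{t-s}$, $s\le t$, is a Brownian motion of variance $\sigma^2$ in its own filtration. For $0\le v\le s\le t$, let $\Gamma_{s,v}$ be the centred Gaussian law with covariance
\[
2s\,\Pi(\nu)+\sigma^2(s-v)\,\nu\otimes\nu ,
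\]
and put $J_s(v,w)=\big(\Gamma_{s,v}*h(t-s,\cdot)[\nu]\big)(x-w\nu)$ for $w\in\R$. Then
\[
\psi^{h,\beta}(t,x,\nu)=\int_0^te^{-s/\tau}J_s(s,W_s)\,\dd s,\qquad\partial_vJ_s+\tfrac{\sigma^2}2\partial_w^2J_s=0 .
\]
It\^o's formula and the stochastic Fubini theorem yield
\[
\psi^{h,\beta}(t,x,\nu)=\int_0^te^{-s/\tau}J_s(0,0)\,\dd s+\int_0^tZ_v\,\dd W_v,\qquad Z_v=\int_v^te^{-s/\tau}\partial_wJ_s(v,W_v)\,\dd s .
\]
The covariance of $\Gamma_{s,v}$ is at least $(2\wedge\sigma^2)(s-v)I$. Hence $\Gamma_{s,v}$ is the convolution of the isotropic Gaussian law with this covariance and a probability measure. We may either use \eqref{smooth}, or write $h=\Delta G$ and put all derivatives on the isotropic kernel. This gives
\[
|J_s(0,0)|\le Ca\min\{1,(N^2s)^{-1}\}\le\frac{Ca}{N\sqrt s},\qquad|\partial_wJ_s(v,w)|\le CaN\min\big\{1,(N^2(s-v))^{-3/2}\big\}.
\]
It follows that the deterministic term is bounded by $Ca\sqrt\tau/N$, and that $|Z_v|\le Ce^{-v/\tau}a/N$. By \eqref{scales}, $a\sqrt\tau/N=\lambda\tau/M$. So the quadratic variation of the stochastic integral is at most $C(\lambda\tau/M)^2$, and the exponential martingale inequality gives
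\begin{equation}\label{tail}
\PP\big(|\psi^{h,\beta}(t,x,\nu)|>C\lambda\tau\big)\le2e^{-M^2/C}.
\end{equation}

On $\Omega_N$ we have $\|\psi^{h,\beta}-\psi^{h,\zeta}\|_\infty\le C\tau aNr=C\lambda\tau$. On the same event, by \eqref{zeta}, \eqref{cell} and \eqref{psibounds}, the Lipschitz constant of $\psi^{h,\zeta}$ on $Q\times\mathbb{S}^{d-1}$ is at most $CN^C$. Since $\lambda\tau\ge N^{-3}$, it suffices to control $\psi^{h,\beta}$ on a deterministic net of at most $CN^C$ points. As $M$ is a positive power of $N$, the lemma follows from \eqref{tail}, a union bound and \eqref{Omega}.
\end{proof}

\begin{lemm}\label{weak}
Let $f,g\in\Reg\cap\X_\alpha(K)$ satisfy $\|f-g\|_*\le N^{-d-5}$, and let $h=f_N-g_N$. Then $\|\psi^{h,\zeta}\|_\infty\le C\lambda\tau$ on $\Omega_N$.
\end{lemm}

\begin{proof}
Expanding \eqref{psi} in a Fourier series, we find for a unit vector $\nu$
\[
\psi^{h,\zeta}(t,x,\nu)=\sum_{k\in\mathbb{Z}^d}e^{ik\cdot x-|k|^2/N^2}\int_0^tm_k(s)\,\mathcal{F}(f-g)(s,k)[\nu]\,\dd s,
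\]
where
\[
m_k(s)=\exp\big(-(t-s)(\tau^{-1}+|\Pi(\nu)k|^2)-i(\zeta_t-\zeta_s)\,k\cdot\nu\big).
\]
On $\Omega_N$ we have $\tau\|\dot\zeta\|_\infty\le M^4a^3\lambda^{-3}N^{-1}\le1$, so that $\int_0^t|m_k'(s)|\,\dd s\le1+|k|$. After an integration by parts, the time integral is at most $2(1+|k|)^2\|f-g\|_*$ in modulus. Summing over $k$, we obtain
\[
\|\psi^{h,\zeta}\|_\infty\le CN^{d+2}\|f-g\|_*\le CN^{-3}\le C\lambda\tau.\qedhere
\]
\end{proof}

\subsection{Summation over scales}
We can now trap all solutions whose fields are weakly close to $f$ between the same two regular solutions.

\begin{prop}\label{sandwich}
Let $N\ge N_0$, and let $f,g\in\Reg\cap\X_\alpha(K)$ satisfy $\|f-g\|_*\le N^{-d-5}$. With probability at least $1-C/N$,
\begin{equation}\label{sand}
u^{f_N-C_0\lambda}-C_0\ell r\ \le\ u^g\ \le\ u^{f_N+C_0\lambda}+C_0\ell r\qquad\text{on }Q .
\end{equation}
\end{prop}

\begin{proof}
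Put $g^{(j)}=g_{2^jN}$, and let $\lambda_j$ and $r_j$ be the numbers \eqref{scales} attached to $2^jN$. Then $\sum_{j\ge0}\lambda_j\le C\lambda$ and $\sum_{j\ge0}r_j\le2r$. We work on the intersection of the events that Lemma \ref{average} provides for $g$ at the scales $2^jN$, $j\ge0$. Its probability is at least $1-C/N$.

We apply Proposition \ref{onescale} at scale $2^jN$ to the pair $g^{(j+1)},g^{(j)}$, in both orders. By monotonicity in the field, for $|c|\le1/2$ and $N\ge N_0$,
\[
u^{g^{(j)}+c-C\lambda_j}-C\ell r_j\ \le\ u^{g^{(j+1)}+c}\ \le\ u^{g^{(j)}+c+C\lambda_j}+C\ell r_j .
\]
In the same way, Lemma \ref{weak} and Proposition \ref{onescale} give
\[
u^{f_N+c-C\lambda}-C\ell r\ \le\ u^{g^{(0)}+c}\ \le\ u^{f_N+c+C\lambda}+C\ell r .
\]
Start from $u^{g^{(n)}}$ with $c=0$ and apply these inequalities successively. The accumulated shifts are at most $C\lambda$, which is less than $1/2$ for $N\ge N_0$. We obtain \eqref{sand} with $u^{g^{(n)}}$ in place of $u^g$, and with $C_0$ independent of $n$.

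Since $g$ is continuous, $\epsilon_n=\|g^{(n)}-g\|_\infty\to0$. Moreover $u^{g-\epsilon_n}\le u^{g^{(n)}}\le u^{g+\epsilon_n}$, and both bounds converge uniformly to $u^g$ by \eqref{shift} and \eqref{path1}. This proves \eqref{sand}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove \eqref{holder} for regular fields $f\ne g$. Let $N=\|f-g\|_*^{-1/(d+5)}$, so that $\lambda=\|f-g\|_*^\theta$. Since $\osc u_0\le C\ell$, we may assume that $N\ge N_0$. Apply Proposition \ref{sandwich} to the pairs $(f,g)$ and $(f,f)$. For every $(t,x)$,
\[
\E|u^f-u^g|(t,x)\le\E\big[u^{f_N+C_0\lambda}-u^{f_N-C_0\lambda}\big](t,x)+2C_0\ell r+C\ell/N .
\]
By \eqref{shift}, the two terms in the bracket are the values of one functional, $\eta\mapsto u^{f_N,\eta}(t,x)$, at the paths $s\mapsto\beta_s\pm C_0\lambda s$. The oscillation of this functional is at most $\osc u_0$. By Lemma \ref{CMlem}, the expectation of the bracket is at most $C\ell\lambda$. This gives \eqref{holder} for regular fields.

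Now let $f\in\X_\alpha$ and let $(f^{(n)})$ be an approximating sequence. It lies in some ball $\X_\alpha(K)$ and is Cauchy for $\|\cdot\|_*$. If $u_0$ is Lipschitz, $(u^{f^{(n)}})$ is therefore Cauchy for the norm $\sup_Q\E|\cdot|$. By contraction, the same holds for continuous $u_0$. Choose a subsequence whose increments are summable in this norm, and define $u^f$ as its pointwise upper limit. This is a progressively measurable solution, and the whole sequence converges to it. Interlacing two approximating sequences shows that the limit does not depend on the sequence. This proves (i). Statements (ii) and (iii) hold for regular fields and pass to the limit.
\end{proof}

\section{Motion of hypersurfaces in rough media}\label{appl}

\subsection{The case of a $C^2$ initial domain}
Convergence of the level set functions does not by itself imply convergence of a prescribed level set. We now show that it does hold for a smooth initial domain, with the same rate. Let $E_0\subset\T$ be open with a nonempty $C^2$ boundary. Let $u_0$ be the signed distance to $\partial E_0$, positive in $E_0$, so that $\ell=1$. The evolving set is
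\[
E^f_t=\{x:u^f(t,x)>0\}.
\]
In this subsection the constants may also depend on $E_0$, and $|E|$ is the volume of a set $E$.

\begin{thm}[Stability of the evolving set]\label{fronts}
Suppose Assumption \ref{exps} holds. For all $f,g\in\X_\alpha(K)$ and $t\le T$,
\begin{equation}\label{vol}
\E\,\big|\{u^f(t,\cdot)\ge0\}\setminus\{u^g(t,\cdot)>0\}\big|\le C\|f-g\|_*^\theta .
\end{equation}
In particular, $\{u^f(t,\cdot)=0\}$ has zero volume almost surely, and
\[
\sup_{t\le T}\E\,\big|E^f_t\,\triangle\,E^g_t\big|\le C\|f-g\|_*^\theta .
\]
\end{thm}

\begin{proof}
It suffices to bound the left side of \eqref{vol} by $C\lambda$ whenever $N\ge N_0$ and $\|f-g\|_*<N^{-d-5}$. Choose $\bar f\in\Reg\cap\X_\alpha(K)$ whose $\|\cdot\|_*$-distance to both $f$ and $g$ is less than $N^{-d-5}$. Put
\[
\varepsilon=C_0r,\qquad v^\pm=u^{\bar f_N\pm C_0\lambda},\qquad D_t=\{v^+(t,\cdot)\ge-\varepsilon\}\setminus\{v^-(t,\cdot)>\varepsilon\}.
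\]
Apply Proposition \ref{sandwich} to $\bar f$ and to approximating sequences for $f$ and $g$ in $\X_\alpha(K)$. For each $(t,x)$, with probability at least $1-C/N$, both $u^f(t,x)$ and $u^g(t,x)$ lie in $[v^-(t,x)-\varepsilon,\,v^+(t,x)+\varepsilon]$. The left side of \eqref{vol} is thus at most $\E|D_t|+C/N$. It remains to show that $\E|D_t|\le C\lambda$.

\emph{Step 1: barriers.} Choose $R>0$ such that $u_0$ is $C^2$, with $|Du_0|=1$, near the set $\{|u_0|\le5R\}$. Let $S(y)=\max\{-R,\min\{y,R\}\}$. Choose $F=Ca\ge1$ larger than $\|\bar f_N\|_\infty+C_0\lambda+\max_{|u_0|\le5R}|\Delta u_0|$, and put $t_0=\varepsilon/F$. For $N\ge N_0$ we have $5\varepsilon\le R$ and $t_0\le T$. Since $M\sqrt{t_0\vee\delta}\to0$, we also have $\sup_{t\le t_0}|\beta_t|<R$ on $\Omega_N$.

Let $\eta$ be a $C^1$ path with $|\eta|\le2R$ on $[0,t_0]$, and let $v$ be either of the solutions $u^{\bar f_N\pm C_0\lambda,\eta}$. In the region $|u_0|<5R$, the function $u_0+\eta_t+Ft$ is a classical supersolution of the equation for $v$, and $u_0+\eta_t-Ft$ is a classical subsolution. For $t\le t_0$, their compositions with $S$ are locally constant in the region $|u_0|>4R$. By Theorem \ref{classical},
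\begin{equation}\label{barrier}
S(u_0+\eta_t-\varepsilon)\le S(v(t,\cdot))\le S(u_0+\eta_t+\varepsilon),\qquad t\le t_0 .
\end{equation}

\emph{Step 2: the case $t\le t_0$.} On $\Omega_N$ we may let $\eta\to\beta$ in \eqref{barrier}. This gives $D_t\subset\{|u_0+\beta_t|\le2\varepsilon\}$, and this set has volume at most $C\varepsilon$. Hence $\E|D_t|\le C\varepsilon+C/N\le C\lambda$.

\emph{Step 3: the case $t\ge t_0$.} Let $\phi$ be the tent function with support $[0,t_0]$ and height $10F$. Then
\[
\int_0^{t_0}\phi=5\varepsilon,\qquad\|\phi\|_{L^2}^2\le100F\varepsilon\le Car\le C\lambda^2 .
\]
Let $\eta$ be a $C^1$ path with $|\eta|\le R$ on $[0,t_0]$. Let $v$ and $\tilde v$ be the solutions with the field $\bar f_N+C_0\lambda$ and the paths $\eta$ and $\eta+\int_0^\cdot\phi$ respectively. By \eqref{barrier}, the inequality $v(t_0,x)>-3\varepsilon/2$ implies $u_0(x)+\eta_{t_0}>-5\varepsilon/2$, which in turn implies $\tilde v(t_0,x)>3\varepsilon/2$.

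Take continuous nondecreasing functions $\Theta_1,\Theta_2:\R\to[0,1]$ that rise from $0$ to $1$ on $[-3\varepsilon/2,-\varepsilon]$ and on $[\varepsilon,3\varepsilon/2]$ respectively. We have shown that $\Theta_1(v)\le\Theta_2(\tilde v)$ at time $t_0$. After time $t_0$ both functions solve the same equation, so the inequality persists. Letting $\eta\to\beta$ and using \eqref{shift}, we find that on $\Omega_N$, for $t\ge t_0$,
\[
v^+(t,x)\ge-\varepsilon\quad\Longrightarrow\quad u^{\bar f_N+C_0\lambda+\phi}(t,x)>\varepsilon .
\]
Lemma \ref{CMlem}, with $\phi_1=C_0\lambda+\phi$ and $\phi_2=-C_0\lambda$, now gives
\[
\PP\big(v^+(t,x)\ge-\varepsilon\big)\le\PP\big(v^-(t,x)>\varepsilon\big)+C\lambda+C/N .
\]
Since $v^-\le v^+$, the event on the right is contained in the event on the left. Hence $\PP(x\in D_t)\le C\lambda$, and we integrate over $x$.
\end{proof}

\subsection{The case of bounded fields}
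For $\alpha=0$, Theorems \ref{main} and \ref{fronts} say that the evolution is continuous along weak-$*$ convergent sequences in $L^\infty(Q)$. In particular, homogenisation requires no cell problem.

\begin{cor}[Homogenisation]\label{homog}
Let $G:Q\times\T\to\R\times\R^d$ be continuous, let $f^{(n)}(t,x)=G(t,x,nx)$, and let $f(t,x)$ be the mean value of $G(t,x,\cdot)$. Then
\[
\sup_{t\le T}\E\,\big|E_t^{f^{(n)}}\triangle\,E_t^f\big|\to0 .
\]
\end{cor}

Next we show that, for the usual discontinuous media, uniqueness does not depend on Definition \ref{def}. Let $f$ be a bounded Borel field, $u_0\in C(\T)$ and $\eta$ a continuous path. We call a function $v$ on $Q$ a \emph{barrier solution} for $\eta$ if
\[
u^{g^-,\eta}\le v\le u^{g^+,\eta}\qquad\text{for all }g^\pm\in\Reg\text{ with }g^-\le f\le g^+\text{ on }Q .
\]
The infimum of the upper bounds is one such function. The notion is very weak. For a $C^1$ path, Theorem \ref{classical} shows that it includes every bounded viscosity solution of \eqref{pde} that attains $u_0$ continuously, where the equation is read through its semicontinuous envelopes. For a continuous path $\eta$, it then includes every pointwise limit of such solutions along $C^1$ paths that converge uniformly to $\eta$. No adaptedness is required.

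\begin{thm}[Path-by-path uniqueness]\label{pbp}
Let $f$ be a bounded Borel field that is continuous at almost every point of $Q$. Almost surely, every barrier solution for the path $\beta$ coincides with $u^f$ almost everywhere in $Q$.
\end{thm}

\begin{proof}
For each of the $d+1$ components $k$ of $f$ and for $y\in Q$, put
\[
\overline k_n(y)=\sup_{y'\in Q}\big(k(y')-n|y-y'|\big),\qquad\underline k_n(y)=\inf_{y'\in Q}\big(k(y')+n|y-y'|\big).
\]
These functions are Lipschitz and uniformly bounded. They satisfy $\underline k_n\le k\le\overline k_n$, and they converge to $k$ at its points of continuity. Let $g^{(n)}$ be the field with components $\overline k_n$, and let $\omega_n=\sum_k(\overline k_n-\underline k_n)$. Then $g^{(n)}-\omega_n\le f\le g^{(n)}+\omega_n$, and both bounds are approximating sequences for $f$ in $\X_0$.

Every barrier solution lies between $\underline u=\sup_nu^{g^{(n)}-\omega_n}$ and $\overline u=\inf_nu^{g^{(n)}+\omega_n}$, and $\underline u\le\overline u$ by monotonicity in the field. On the other hand, Theorem \ref{main}(i) gives $\overline u\le u^f\le\underline u$ almost surely at each point of $Q$. We conclude by Fubini's theorem.
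\end{proof}

We end with two examples based on flat hypersurfaces.

\begin{remark}
The noise cannot be omitted. Let $\sigma=0$, $u_0=u_0(x_1)$ and $f^{(n)}=(0,(2+\cos nx_1)e_1)$. Then \eqref{spde} is a linear transport equation. As $n\to\infty$ its characteristics move at the harmonic mean $\sqrt3$ of the velocity, whereas the weak limit of the velocity is $2$. So \eqref{holder} and Corollary \ref{homog} fail.
\end{remark}

\begin{remark}\label{half}
For $\sigma>0$, the stability estimates fail at $\alpha=1/2$ because of the stochastic Stokes drift of \cite{JL}. The fields $f^{(n)}=(\sqrt n\cos(nx_1-n^2t),0)$ are bounded in $\X_{1/2}$, and $\|f^{(n)}\|_*\to0$. Let $E_0$ be a slab orthogonal to $e_1$. Until the two faces meet, the face with outer normal $e_1$ is $\{x_1=X_t\}$, where
\[
\dd X=\sqrt n\cos Y\,\dd t+\sigma\,\dd B,\qquad Y_t=nX_t-n^2t .
\]
Put $\kappa=\sigma^2/2$ and $\chi=(\kappa\cos+\sin)/(1+\kappa^2)$, so that $\kappa\chi''-\chi'=-\cos$. It\^o's formula for $n^{-3/2}\chi(Y)$ gives, in $L^2(\PP)$,
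\[
\int_0^t\sqrt n\cos Y_s\,\dd s=\int_0^t\chi'(Y_s)\cos Y_s\,\dd s+O(n^{-1/2}).
\]
The same computation shows that a trigonometric polynomial in $Y$ with zero mean has time integral $O(n^{-1/2})$. Hence $X_t\to X_0+\sigma B_t+t/(2+2\kappa^2)$, which is not the motion for $f=0$. We do not know whether the estimates hold for $1/9\le\alpha<1/2$.
\end{remark}

\appendix

\section{Proof of Lemma \ref{gap}}\label{app}

Put $u=u^{f,\zeta}$ and $v=u^{g,\eta}+2\ell\max\rho(0,\cdot,\cdot)$, and regard both as periodic functions on $\R^d$. Let $\rho_0=\min\rho>0$ and
\[
\Theta(s)=(1+\osc u_0)\,(s_+/\rho_0)^3,\qquad\varphi(t,x,y)=\Theta\big(\Psi(t,x,y-x)\big).
\]
The function $\varphi$ vanishes for $0<|y-x|\le\rho_0$. Extended by zero to the diagonal, it is $C^1$ in $t$ and $C^2$ in $(x,y)$.

Suppose that $u>v$ at some point. For small $\epsilon>0$, the function
\[
u(t,x)-v(t,y)-\varphi(t,x,y)-\frac{\epsilon}{T-t}
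\]
then has a positive supremum. By periodicity and the growth of $\varphi$, this supremum is attained at a point $(t,x,y)$ with $t<T$. Put $z=y-x$. Since $u-v\le\osc u_0$ at any pair of points, either $z=0$ or $\Psi<\rho_0$, and in the latter case $|z|<2\rho$. It follows that $t>0$, because $u(0,x)\le v(0,y)$ whenever $|z|\le2\max\rho(0,\cdot,\cdot)$.

We apply the parabolic theorem on sums \cite[Theorem 8.3]{CIL}. Its boundedness hypothesis holds because the right side of \eqref{pde} is locally bounded. Let $\mathbf A=D^2_{(x,y)}\varphi$ at the maximum point. For each $\epsilon'>0$, the theorem provides numbers $b_1,b_2$ and symmetric matrices $X,Y$ with the following properties. The triple $(b_1,D_x\varphi,X)$ lies in the closed parabolic superjet of $u$ at $(t,x)$. The triple $(b_2,-D_y\varphi,Y)$ lies in the closed parabolic subjet of $v$ at $(t,y)$. Moreover
\begin{equation}\label{ishii}
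b_1-b_2=\partial_t\varphi+\frac{\epsilon}{(T-t)^2},\qquad\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le\mathbf A+\epsilon'\mathbf A^2 .
\end{equation}

Assume first that $z=0$ or $\Psi\le0$. Then $\partial_t\varphi$, $D\varphi$ and $\mathbf A$ vanish, so $X\le0\le Y$. The viscosity inequalities at zero gradient give $b_1\le0\le b_2$, which contradicts \eqref{ishii}.

Hence $\rho<|z|<2\rho$ and $\kappa:=\Theta'(\Psi)>0$. We have
\[
\partial_t\varphi=-\kappa\,\partial_t\rho,\qquad D_x\varphi=-\kappa p,\qquad-D_y\varphi=-\kappa q .
\]
Both gradients are nonzero, and the corresponding normals in \eqref{pde} are $\hat p$ and $\hat q$. Subtracting the two viscosity inequalities, we obtain
\begin{equation}\label{subtract}
\begin{split}
\frac{\epsilon}{T^2}\le{}&\kappa\,\partial_t\rho+\tr\big(\Pi(\hat p)X\big)-\tr\big(\Pi(\hat q)Y\big)\\
&+\kappa\big(f(t,x)[\hat p]+\dot\zeta_t\big)|p|-\kappa\big(g(t,y)[\hat q]+\dot\eta_t\big)|q| .
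\end{split}
\end{equation}
We test the matrix inequality in \eqref{ishii} on the vectors $(\Pi(\hat p)e_i,\Pi(\hat q)e_i)$. In the coordinates $(x,z)$ these are the vectors $w_i$, and
\[
D_{(x,z)}\Psi\cdot w_i=-p\cdot\Pi(\hat p)e_i+q\cdot\Pi(\hat q)e_i=0 .
\]
The term containing $\Theta''$ therefore drops out, and
\[
\tr\big(\Pi(\hat p)X\big)-\tr\big(\Pi(\hat q)Y\big)\le\kappa\sum_{i=1}^dD^2_{(x,z)}\Psi\,w_i\cdot w_i+2d\,\epsilon'\|\mathbf A\|^2 .
\]
We insert this into \eqref{subtract}, use \eqref{gapineq} and let $\epsilon'\to0$. This gives $\epsilon/T^2\le0$, a contradiction. \qed

\end{document}
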